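# The KdV equation on star graphs and half-lines is well-posed in $H^{-1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local well-posedness of the Korteweg–de Vries equation at regularity $H^{-1}$ on every star graph of half-lines, for all vertex conditions that satisfy a Lopatinskii condition. The index $-1$ is optimal. The best previous results required $s>-1/2$ on star graphs and $s\ge-3/4$ on the right half-line. We also identify the phase space below $s=-1/2$, where the product of the edge Sobolev spaces is in general the wrong space.

## 1. Introduction and results

### 1.1. The problem

Let $\mathcal G$ be a star graph with $n\ge1$ edges $E_e=\{x:\varepsilon_ex>0\}$, $\varepsilon_e=\pm1$. Of these, $n_-$ are negative and $n_+$ are positive. On each edge we consider real solutions of
$$u_t+u_{xxx}=3(u^2)_x.\tag{1}$$
The function $-6u$ solves KdV in the normalization of [C1]. At $x=0$ the vector $u=(u_e)$ satisfies
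$$A_0u=g_0,\qquad A_1u_x+A_{10}u=g_1,\qquad A_2u_{xx}+A_{21}u_x+A_{20}u+Q_0(u)=g_2.\tag{2}$$
The real matrices $A_j,A_{ji}$ have $d_j\ge0$ rows, where $d_0+d_1+d_2=d:=2n_-+n_+$. The map $Q_0$ is homogeneous quadratic and may be zero.

Let $\mathcal Y$ be the $d$-dimensional space of $y=(y_e)$ such that $y_e+y_e'''=0$ and $y_e$ decays on $E_e$. Thus $y_e$ is a multiple of $e^{-x}$ on a positive edge, and $y_e''-y_e'+y_e=0$ on a negative edge. Our only hypothesis is:

**(L)** If $y\in\mathcal Y$ and $A_jy^{(j)}(0)=0$ for $j=0,1,2$, then $y=0$.

### 1.2. Previous results

Cavalcante [C1] proved local well-posedness on the Y-junction ($n_-=1$, $n_+=2$) for $-\frac12<s<\frac32$, $s\ne\frac12$. He treats two families of vertex conditions and assumes that a matrix $\mathbf M$ is invertible. Cavalcante and Marques [CM] obtained the same range on general star graphs, for a family of dissipative conditions and again under a matrix hypothesis. For related work on dynamics, see [AC, CD].

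On half-lines, the range $s>-\frac34$ is due to Holmer [H] and, on the right half-line, also to Bona, Sun and Zhang [BSZ1]. Cavalcante [C2] recently reached $s=-\frac34$ on the right half-line. The range $s>-1$ was known there for exponentially weighted data [BSZ2]. On the line, Killip and Vişan [KV] proved well-posedness in $H^{-1}$, which is sharp by Molinet [M].

### 1.3. Spaces and solutions

For a half-line $E$, let $H^s(E)$ be the space of restrictions to $E$ of elements of $H^s(\mathbb R)$. Let $\widetilde H^s(E)$ be the subspace of $H^s(\mathbb R)$ of elements supported in $\overline E$. The two spaces coincide for $|s|<\frac12$. Their products over the edges are denoted $H^s(\mathcal G)$ and $\widetilde H^s(\mathcal G)$. The data $(\phi,g)$ lie in
$$\mathcal D^s=\widetilde H^s(\mathcal G)\times\prod_{j=0}^2\widetilde H^{(s+1-j)/3}(\mathbb R_+)^{d_j}.$$

Put $L=\partial_t+\partial_x^3$. For a function $v$ on $(0,T)\times E$, let $\mathbb 1v$ be its extension by zero to $(-\infty,T)\times\mathbb R$. We say that $v$ has *flux* $H$, *datum* $v_0$ and *traces* $b=(b_0,b_1,b_2)$ if
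$$L(\mathbb 1v)=\partial_x(\mathbb 1H)+\delta(t)v_0+\varepsilon\big(b_0(t)\delta''(x)+b_1(t)\delta'(x)+b_2(t)\delta(x)\big).\tag{3}$$
A smooth solution of $Lv=H_x$ satisfies (3) with $v_0=1_Ev(0)$ and $b=(v,v_x,v_{xx}-H)|_{x=0}$.

A *solution* of (1)–(2) is a family $u_e\in L^2_{loc}([0,T]\times\overline{E_e})$ with flux $3u_e^2$, datum $\phi_e$, and traces $a_j\in\widetilde H^{-j/3}(\mathbb R_+)^n$ that satisfy
$$Ba+(0,0,Q(a_0))=g\qquad\text{for }t<T.\tag{4}$$
Here $B$ is the linear part of the left side of (2), and $Q(a_0)=Q_0(a_0)+3A_2a_0^2$. Products of vectors are taken componentwise.

The *Kato class* consists of those $u\in L^\infty_tL^2(\mathcal G)$ with $e^xu\in L^2_tH^1(\mathcal G)$. The *phase space* is $\mathbf H^s=H^s(\mathcal G)$ for $-\frac12<s<0$, and
$$\mathbf H^s=\widetilde H^s(\mathcal G)\big/\{c\,\delta:\ c\in\mathbb R^n,\ A_2(\varepsilon c)=0\}\qquad\text{for }-1\le s<-\tfrac12 .$$
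If $d_2=0$, this is again $H^s(\mathcal G)$.

### 1.4. New results

**Theorem 1.** Assume (L). There is $c_*>0$ such that the following holds for every $R\ge1$ and $T=c_*R^{-6}$. There is a map $\Phi$ that assigns a solution $u$ on $[0,T]$ to each datum with $\|(\phi,g)\|_{\mathcal D^{-1}}<R$, with these properties.

(a) For every $-1\le s<0$, $\Phi$ is continuous from the data in $\mathcal D^s$, with the $\mathcal D^s$ topology, to $C([0,T];H^s(\mathcal G))\cap L^2_{loc}$. Moreover $u(0)=\phi$ on the open edges.

(b) Let $(\phi,g)\in\mathcal D^0$, with $\phi$ compactly supported. Then $u$ is in the Kato class. Every solution with these data on $[0,T']\subset[0,T]$ that is in the Kato class, or in $L^\infty_tH^1(\mathcal G)$, equals $u$.

(c) Let $g_2=0$ and $s\in[-1,0)\setminus\{-\frac12\}$. Then $u$ depends on $\phi$ only through its class in $\mathbf H^s$. The map $\Phi$ is continuous into $C([0,T];\mathbf H^s)$, and $u(0)=\phi$ in $\mathbf H^s$.

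The data in (b) are dense, so $\Phi$ is the unique continuous extension of the regular solution map. This is the notion of well-posedness used in [KV].

**Theorem 2 (sharpness).** Assume (L) and let $g=0$.

(a) There are $\phi_m,\phi$ in the domain of $\Phi$, smooth and compactly supported in one open edge, such that $\phi_m\to\phi$ in $H^s$ for every $s<-1$. However, for no $T'>0$ does $\Phi(\phi_m)$ converge to $\Phi(\phi)$ in distributions on $(0,T')\times\mathcal G$.

(b) If $d_2\ge1$ and $-1\le s<-\frac12$, there are smooth data that tend to $0$ in $H^s(\mathcal G)$ and whose solutions do not tend to $0$.

By (b), the theorem of [C1] cannot be extended below $-\frac12$ without changing the phase space.

Condition (L) holds in the following cases.

* **The Y-junction of [C1].** The columns of $\mathbf M$ are the vertex operator applied to complex multiples of four elements of $\mathcal Y$. So invertibility of $\mathbf M$ implies (L), for both families. For example, for the conditions $u=\alpha_2v=\alpha_3w$, $u_x=\beta_2v_x+\beta_3w_x$, $u_{xx}=\kappa_2v_{xx}+\kappa_3w_{xx}$, (L) reads $\alpha_2\alpha_3+\alpha_3(\beta_2+\kappa_2)+\alpha_2(\beta_3+\kappa_3)\ne0$.
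* **All the vertex conditions of [CM], with no matrix hypothesis.** For $y\in\mathcal Y$ we have $2\|y\|_2^2=\sum_e\varepsilon_e(2y_ey_e''-y_e'^2)(0)$. Those conditions make the right side nonpositive.
* **Half-lines.** One prescribes $u(t,0)$ on the right half-line, and $u(t,0)$, $u_x(t,0)$ on the left one. Theorem 1 gives well-posedness in the unweighted spaces $H^{-1}(\mathbb R_\pm)$.

The results are local in time, and we do not claim Lipschitz dependence. At the exceptional index $s=-\frac12$ we prove Theorem 1(a), but not (c).

### 1.5. Method and cited results

A Miura map on each edge turns (1) into the Gardner equation in $L^2$. We represent the effect of the vertex by a boundary potential and a compactly supported force. In an exponentially weighted norm the Gardner flow is Lipschitz in this force, while in the initial datum we need only continuity. This allows a contraction argument with the datum as a parameter.

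Local smoothing and exponential weights are due to Kato [K]. The use of the Miura map at this regularity follows Buckmaster and Koch [BK], and the use of a large spectral parameter for equicontinuity follows [KV]. Boundary forcing and Laplace-transform potentials come from [CK] and [BSZ1]. Theorem 2(a) adapts the argument of [M].

Besides textbook facts, we use two results.

* **[KV, Theorems 1.1 and 1.2].** If Schwartz data converge in $H^{-1}(\mathbb R)$, the solutions of (1) on the line converge in $C([0,1];H^{-1})$ and in $L^2$ on compact subsets of space-time.
* **Classical local theory** (see [K]). A generalized KdV equation with $H^\infty$ datum and $C_c^\infty$ force has a unique $H^\infty$ solution, which continues as long as its $H^2$ norm stays bounded.

## 2. Notation and the Miura map

Time runs over $(0,1)$ unless stated otherwise. Put $I_m=[m,m+1]$ and $\|v\|_{L^p_{ul}}=\sup_{m\in\mathbb Z}\|v\|_{L^p((0,1)\times I_m)}$. Define
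$$\|v\|_X=\|v\|_{L^\infty L^2}+\|v_x\|_{L^2_{ul}},\qquad \|v\|_Y=\|v\|_{L^\infty L^2}+\|v\|_{L^6_{ul}},$$
$$\|v\|_W^2=\sum_me^{2m}\Big(\|v\|^2_{L^\infty L^2(I_m)}+\|v_x\|^2_{L^2L^2(I_m)}\Big).$$
The inequality $\|v\|_{L^6(I_m)}^6\lesssim\|v\|_{L^2(I_m)}^4\|v\|_{H^1(I_m)}^2$ and Hölder's inequality give
$$\|v\|_{L^6_{ul}}\lesssim\|v\|_{L^\infty L^2}^{2/3}\|v\|_X^{1/3},\qquad \|e^x\omega v\|_{L^2}\lesssim\|\omega\|_{L^3_{ul}}\|v\|_W.\tag{5}$$

We track regularity with a parameter $K\ge1$. **All implicit constants are independent of $K$.** For a space $Z$ such as $X$, $Y$, $L^2$ or $L^2H^{-1}$, put
$$\|v\|_{Z;K}=K^{-1}\|v\|_Z+\sup_{|x'|\le1/K}\|v(\cdot+x')-v\|_Z ,$$
where the translation is in $x$. Mollification at scale $1/K$ shows that
$$\|v\|_{Z;K}\approx\inf_{v=v^0+v^1}\Big(\|v^0\|_Z+K^{-1}\big(\|v^1\|_Z+\|v^1_x\|_Z\big)\Big).\tag{6}$$
For $K=1$ this is equivalent to $\|v\|_Z$.

Fix a sign $\iota=\pm1$ and define
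$$M_Kr=\iota r_x+2Kr+r^2,\qquad N_K(r)=2r^3+6Kr^2,\qquad R_K=(\iota\partial_x+2K)^{-1}.$$
Write $M=M_1$ and $N=N_1$. The Miura–Gardner identity is
$$L(M_Kr)-3\partial_x(M_Kr)^2=(\iota\partial_x+2K+2r)\big(Lr-\partial_xN_K(r)\big).\tag{7}$$

The kernel of $R_K$ is $e^{-2K|x|}1_{\iota x>0}$, so $\|R_K\|_{L^1\to L^2}\le\frac12$. If $\|R_Ku\|_2\le\frac14$, the map $v\mapsto R_K(u-v^2)$ is therefore a contraction of the ball $\|v\|_2\le\frac12$. Its fixed point $M_K^{-1}u$ satisfies
$$\|M_K^{-1}u-M_K^{-1}\tilde u\|_2\le2\|R_K(u-\tilde u)\|_2.\tag{8}$$
The fixed point depends smoothly on $u$, and it lies in $H^\infty$ if $u$ does. Its restriction to a half-line $\{\iota x<x_0\}$ depends only on the restriction of $u$ to that half-line.

We also need an elementary ODE bound. Suppose $(\pm\partial_x+2K+\omega)\theta=\vartheta$, with $\theta,\vartheta\in L^2$ and $\|\omega\|_2\le1$. Since $|\int_x^{x'}\omega|\le\frac14+|x-x'|$, an integrating factor gives $|\theta|\lesssim e^{-K|\cdot|}*|\vartheta|$. Young's inequality and the equation then give
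$$K\|\theta\|+\|\theta_x\|\lesssim\|\vartheta\|\tag{9}$$
in $L^2(\mathbb R)$, and in $L^2(e^{-|x-m|}dx)$ uniformly in $m$. Hence (9) also holds in $L^2_{ul}$ for functions of $(t,x)$.

**Lemma 3.** Let $r$ be small in $L^2$, and put $v=M_K^{-1}Mr$ and $p=v-r$. Then
$$\|p\|_{H^1}\lesssim K\|v\|_2,\qquad \|v\|_2\approx\|R_KMr\|_2\approx\|r\|_{L^2;K}.$$

*Proof.* The equality $M_Kv=Mr$ can be written
$$(\iota\partial_x+2+v+r)p=-2(K-1)v.\tag{10}$$
So (9) bounds $p$. By (6) and (8), $\|r\|_{L^2;K}\lesssim\|v\|_2\lesssim\|R_KMr\|_2$.

Conversely, let $r=r^0+r^1$, so that $Mr=(\iota\partial_x+2+r)r^0+(\iota\partial_x+2+r)r^1$. After applying $R_K$, these two terms have $L^2$ norms $O(\|r^0\|_2)$ and $O(K^{-1}\|r^1\|_{H^1})$. ∎

## 3. The Gardner equation with a localized force

**Lemma 4.** Suppose $e^xv_0,e^xH,e^xH_0\in L^2$. The problem $Lv=H_x+H_0$, $v(0)=v_0$ on the line has exactly one solution with $e^xv\in L^2_{t,x}$, and
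$$\|v\|_W\lesssim\|e^xv_0\|_2+\|e^xH\|_{L^2}+\|e^xH_0\|_{L^2}.$$

*Proof.* The function $e^xv$ solves an equation with the parabolic operator $\partial_t+(\partial_x-1)^3$. The Fourier transform gives existence and uniqueness, and it suffices to prove the estimate for $C_c^\infty$ data.

The weight $\psi_m=e^{2x}\operatorname{sech}^2\frac{x-m}2$ satisfies $\psi_m\le\psi_m'\le3\psi_m$ and $|\psi_m'''|\lesssim\psi_m$. We have
$$\frac d{dt}\int\psi_mv^2+3\int\psi_m'v_x^2=\int\psi_m'''v^2-2\int H(\psi_mv)_x+2\int\psi_mvH_0.$$
Cauchy–Schwarz and Gronwall give
$$\sup_t\int\psi_mv^2+\iint\psi_mv_x^2\lesssim\int\psi_mv_0^2+\iint\psi_m(H^2+H_0^2).$$
Now sum over $m$, using $\psi_m\approx e^{2m}$ on $I_m$ and $\sum_m\psi_m\approx e^{2x}$. ∎

Let $\mathcal F$ be the closure of $C_c^\infty((0,1)\times(-4,4))$ in $L^2H^{-1}$, with the norms of that space. Consider, on the line,
$$L\rho=\partial_xN(\rho)+f,\qquad\rho(0)=r_0.\tag{11}$$

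**Proposition 5.** There is $\eta_0>0$ such that, on the set $\|r_0\|_2+\|f\|_{\mathcal F}<\eta_0$, the solution map of (11) extends from $C_c^\infty$ data to a continuous map $S$ into $C([0,1];L^2)\cap L^2H^1_{loc}$. Put
$$\rho=S(r_0,f),\qquad q=S(r_0,0),\qquad w=\rho-q,\qquad G=N(\rho)-N(q),$$
and use tildes for a second pair of data. For data of size at most $\eta<\eta_0$:

(i) $\|\rho\|_{X;K}\lesssim\|r_0\|_{L^2;K}+\|f\|_{\mathcal F;K}$.

(ii) $\|w-\tilde w\|_W+\eta^{-1}\|e^x(G-\tilde G)\|_{L^2}\lesssim\|f-\tilde f\|_{\mathcal F}+\|q-\tilde q\|_{L^6_{ul}}$.

(iii) If $f$ is supported in $|x|\le2$, then $\|e^xG\|_{L^2;K}\lesssim\eta\,(\|r_0\|_{L^2;K}+\|f\|_{\mathcal F;K})$.

(iv) If in addition $f\in L^2$, and $r_0\in H^1$ has compact support, then $\rho,\rho_x\in W$.

*Proof.* In Steps 1–3 the data are in $C_c^\infty$.

**Step 1: smooth solutions.** If $Lv=\partial_xN_K(v)+f_K$, then
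$$\frac d{dt}\int\psi v^2+\int\psi'(3v_x^2+3v^4+8Kv^3)=\int\psi'''v^2+2\int\psi vf_K.\tag{12}$$
Take $K=1$, $v=\rho$ and $\psi=2+\tanh(x-m)$. We have $3\rho^4+8\rho^3\ge-6\rho^2$, and the time integral of the last term is $O(\|f\|_{\mathcal F}\|\rho\|_X)$. Gronwall's inequality gives $\|\rho\|_X\lesssim\eta$ on the interval of existence.

By (7), $u=M\rho$ solves KdV with force $(\iota\partial_x+2+2\rho)f$. This force is bounded in $L^2$, so $u$ is bounded in $L^2$. Since $\|u\|_2^2=\|\rho_x\|_2^2+\|2\rho+\rho^2\|_2^2$, both $\rho$ and the force are then bounded in $H^1$. The identity for the energy $\int(\frac12u_x^2+u^3)$ now bounds $u$ in $H^1$, and hence $\rho$ in $H^2$. So $\rho$ is smooth on $[0,1]$.

**Step 2: proof of (i).** Let $v=M_K^{-1}u$ and $f_K=Lv-\partial_xN_K(v)$. Then $\|v\|_{L^\infty L^2}\lesssim\eta$, and by (7)
$$(\iota\partial_x+2K+2v)f_K=(\iota\partial_x+2+2\rho)f.$$
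We use (12) with the same $\psi$.

Applying (9) to $(\iota\partial_x+2K+v)v=u$ gives $K\|v\|_{L^2_{ul}}\lesssim\|u\|_{L^2_{ul}}\lesssim\eta$. Therefore
$$K\iint\psi'|v|^3\lesssim\eta\|v\|_{L^4_{ul}}^2\lesssim\eta\|v\|_X^2.$$

For the force term, let $\theta$ solve $(-\iota\partial_x+2K+2v)\theta=\psi v$. Then
$$\int\psi vf_K=\int f\,\Theta,\qquad\Theta=(-\iota\partial_x+2+2\rho)\theta.$$
By (9), $K\|\theta\|_{L^\infty L^2}+\|\theta\|_{L^\infty H^1}\lesssim\|v\|_{L^\infty L^2}$. The derivative $\theta_x$ solves the same ODE with right side $(\psi v)_x-2v_x\theta$. So (9) also gives $K\|\theta_x\|_{L^2_{ul}}+\|\theta_{xx}\|_{L^2_{ul}}\lesssim\|v\|_X$. Using $H^1(I_m)\subset L^\infty(I_m)$ and $\|\rho\|_X\lesssim\eta$, we get
$$K\|\Theta\|_{L^2_{ul}}+\|\Theta_x\|_{L^2_{ul}}\lesssim\|v\|_X.$$
Multiply $\Theta$ by a cutoff equal to $1$ on $[-4,4]$, and split $f$ as in (6). This gives $|\int_0^t\!\int f\Theta|\lesssim\|f\|_{\mathcal F;K}\|v\|_X$.

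For small $\eta_0$, (12) and Lemma 3 now yield
$$\|v\|_X\lesssim\|r_0\|_{L^2;K}+\|f\|_{\mathcal F;K}.\tag{13}$$
Let $p=v-\rho$. By Lemma 3, $\|p\|_{L^\infty H^1}\lesssim K\|v\|_{L^\infty L^2}$. Differentiating (10) gives
$$(\iota\partial_x+2+v+\rho)p_x=-2(K-1)v_x-(v+\rho)_x\,p,$$
so $\|p_{xx}\|_{L^2_{ul}}\lesssim K\|v\|_X$ by (9). The splitting $\rho=v-p$ and (6) prove (i).

**Step 3: weighted bounds.** Each of $w,\rho,\rho_x$ solves an equation $LV=(\omega V)_x+f_V$. Here the datum and $f_V$ are in $C_c^\infty$, the functions $\omega,\omega_x$ are bounded, and $\|\omega\|_{L^3_{ul}}\lesssim\eta$. The energy estimate with weight $e^{2x}/(1+\nu e^{2x})$, $\nu\downarrow0$, gives $e^xV\in L^\infty L^2$. Thus $V\in W$ by Lemma 4.

By (5) we can absorb the term $\omega V$ in Lemma 4. This gives
$$\|w\|_W\lesssim\|f\|_{\mathcal F},\qquad\|\rho\|_W+\|\rho_x\|_W\lesssim\|e^xr_0\|_{H^1}+\|f\|_{L^2}.\tag{14}$$
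With $\Xi=|q|+|\tilde q|+|w|+|\tilde w|$ we have pointwise
$$|G-\tilde G|\lesssim(\Xi+\Xi^2)|w-\tilde w|+(1+\Xi)|q-\tilde q||\tilde w|.$$
By (5) and (14),
$$\|e^x(G-\tilde G)\|_{L^2}\lesssim\eta\|w-\tilde w\|_W+\eta\|q-\tilde q\|_{L^6_{ul}}.$$
Lemma 4, applied to $L(w-\tilde w)=(G-\tilde G)_x+f-\tilde f$, proves (ii).

**Step 4: extension.** Let smooth data $(r_0^m,f^m)$ converge in $L^2\times\mathcal F$. The functions $Mq^m$ solve (1) on the line, and their data converge in $H^{-1}$. By [KV] and (8), $q^m$ converges in $C_tL^2$, hence in $L^6_{ul}$ by (5). Also, $\iota q_x^m=Mq^m-2q^m-(q^m)^2$ converges in $L^2_{loc}$ by [KV]. By (ii), $w^m$ converges in $W$. So $\rho^m$ converges in $L^2H^1_{loc}$, and in $C_tL^2(-J,\infty)$ for every $J$.

It remains to control the mass near $-\infty$. Put
$$\nu(K)=\sup_m\big(\|r_0^m\|_{L^2;K}+\|f^m\|_{\mathcal F;K}\big).$$
By compactness, $\nu(K)\to0$ as $K\to\infty$. By Step 2, $\rho^m=v-p$ with $\|v\|_X\lesssim\nu(K)$ and $\|p\|_{L^\infty H^1}\lesssim K$. Apply (12) to $\rho^m$, with a cutoff at integer scale $J>4$ that equals $1$ for $x<-2J$ and $0$ for $x>-J$. Using $\|\rho\|_{L^4(I)}^4\lesssim\eta^2\|\rho\|^2_{H^1(I)}$ on unit intervals, we obtain
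$$\begin{aligned}\sup_t\int_{x<-2J}(\rho^m)^2&\lesssim\int_{x<-J}(r_0^m)^2+\frac1J\iint_{-2J<x<-J}\big((\rho_x^m)^2+(\rho^m)^2\big)\\&\lesssim\int_{x<-J}(r_0^m)^2+\nu(K)^2+\frac{K^2}J.\end{aligned}$$
Choose $K$ large and then $J$ large. It follows that $\rho^m$ converges in $C_tL^2(\mathbb R)$.

Thus the solution map has a continuous extension $S$. The limit solves (11), and (i), (ii) and (14) pass to the limit. This gives (iv) as well. For (iii), apply (ii) with $(\tilde r_0,\tilde f)$ equal first to $(r_0,0)$ and then to a translate of $(r_0,f)$, and use (i) for $q$. ∎

## 4. Linear theory at the vertex

A hat denotes the Laplace transform in time, at $\lambda=\gamma+i\tau$. Put $k=\lambda^{1/3}$ with $|\arg k|<\pi/6$. We take $\gamma$ large, so that $\operatorname{Re}k\ge2$.

Let $\mathcal H^\sigma$ be the space of distributions $h$ supported in $t\ge0$ with $e^{-\gamma t}h\in H^{\sigma/3}(\mathbb R)$. The functions in $C_c^\infty(0,\infty)$ are dense in it. Put
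$$\|h\|_\sigma=\big\||k|^\sigma\hat h\big\|_{L^2_\tau},\qquad\|h\|_{\sigma;K}=\big\||k|^\sigma\min(1,|k|/K)\,\hat h\big\|_{L^2_\tau}.$$
By Paley–Wiener, polynomially bounded holomorphic multipliers on $\operatorname{Re}\lambda\ge\gamma$ preserve support in $t\ge0$. The multipliers $k/(K+k)$ and $K/(K+k)$ therefore show that
$$\|h\|_{\sigma;K}\approx\inf_{h=h^0+h^1}\big(\|h^0\|_\sigma+K^{-1}\|h^1\|_{\sigma+1}\big).\tag{15}$$
Gardner traces will lie in $\mathbf B=\mathcal H^1\times\mathcal H^0\times\mathcal H^{-1}$. KdV traces and $g$ will lie in $\mathbf A=\mathcal H^0\times\mathcal H^{-1}\times\mathcal H^{-2}$. Components may be vector valued.

### 4.1. Traces of solutions on the line

**Lemma 6.** Let $Lv=H_x+H_0$ on $(0,\infty)\times\mathbb R$, with $v(0)=v_0$ compactly supported. The traces $b=(v,v_x,v_{xx}-H)|_{x=0}$, defined by continuity from smooth data, satisfy
$$\|b\|_{\mathbf B;K}\lesssim\sum_\pm\|1_{\pm x>0}v_0\|_{L^2;K}+\|e^{x-\gamma t}H\|_{L^2;K}+K^{-1}\|e^{x-\gamma t}H_0\|_{L^2}.$$

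*Proof.* Let $\mu_\pm=ke^{\pm i\pi/3}$, so that $\operatorname{Re}\mu_\pm>0$. The Green function of $\lambda+\partial_x^3$ is
$$\Gamma(x)=\frac{e^{-kx}}{3k^2}\quad(x>0),\qquad\Gamma(x)=-\sum_\pm\frac{e^{\mu_\pm x}}{3\mu_\pm^2}\quad(x<0).$$
Its derivatives away from $0$ satisfy
$$\|e^x\Gamma^{(j)}\|_{L^1\cap L^2}\lesssim|k|^{j-2}.\tag{16}$$
For $j=0,1,2$ we have
$$\hat b_j=\int\Gamma^{(j)}(-x)(v_0+\hat H_0)\,dx+\int\Gamma^{(j+1)}(-x)\hat H\,dx.\tag{17}$$
For $j=2$, the delta function in the third derivative of $\Gamma$ is cancelled by the term $-H$ in $b_2$.

By (16), the $H_0$ term is $O(|k|^{j-2}\|e^x\hat H_0\|_2)$ and the $H$ term is $O(|k|^{j-1}\|e^x\hat H\|_2)$. Integration by parts on each half-line shows that the $H$ term is also $O(|k|^{j-2}\|e^x\hat H\|_{H^1})$. Together with (6), this handles $H$ and $H_0$.

For $\mu\in\{k,\mu_+,\mu_-\}$, the curve $\tau\mapsto\mu$ lies in the right half-plane. Its arclength element is $d\tau/(3|k|^2)$, and its tangent direction stays within $\pi/3$ of a fixed direction. It is therefore a rotated Lipschitz graph, and its arclength is a Carleson measure. Carleson's embedding theorem for the Hardy space $H^2$ gives
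$$\int|k|^{-2}\Big|\int_0^\infty e^{-\mu x}V(x)\,dx\Big|^2d\tau\lesssim\|V\|_2^2.$$
This bounds the $v_0$ term in $\mathcal H^{1-j}$. If $V\in H^1$ and $V(0)=0$, integration by parts gains a factor $|k|^{-1}$. Finally, split $1_{\pm x>0}v_0$ as in (6), using a mollifier supported in $\pm x>0$, so that the smooth part vanishes at $0$. ∎

### 4.2. Boundary potentials

Fix an even $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and a real basis $y^1,\dots,y^d$ of $\mathcal Y$. For $h\in(\mathcal H^1)^d$ define $z$ by
$$\hat z_e(\lambda,x)=\sum_l\hat h_l(\lambda)\,y_e^l(kx),\qquad x\in E_e,$$
and extend $z_e$ evenly in $x$. From now on we usually omit the index $e$.

The function $z$ is real, vanishes for $t<0$, and solves $Lz=0$ on $E$. Denote its traces by $b[z]$, and put
$$\mathcal Ch=1_E[\partial_x^3,\chi]z=1_E\big((3\chi'z_x)_x+\chi'''z\big).$$

**Lemma 7.** We have $z\in C([0,1];L^2)$, $z(0)=0$, $\|z\|_X\lesssim\|h\|_1$, and $e^xz\in L^2((0,1)\times E)$. If $h\in\mathcal H^2$, then $z\in L^2H^2_{loc}(\overline E)$. Moreover
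$$\|z\|_{Y;K}+\|\mathcal Ch\|_{\mathcal F;K}+\|b[z]\|_{\mathbf B;K}\lesssim\|h\|_{1;K}.$$

*Proof.* The functions $y^l_e(kx)$ are combinations of $e^{-kx}$ on positive edges and of $e^{\mu_\pm x}$ on negative edges. Hence $\|\partial_x^jz(\cdot,x)\|_{\sigma-j}\lesssim\|h\|_\sigma$ for $x\in E$, with an extra factor $e^{-2x}$ on positive edges.

For $h\in C_c^\infty(0,\infty)$, the function $z$ is smooth with values in $H^\infty(E)$, because $\operatorname{Re}\mu_\pm\gtrsim|k|^{-2}$. For $t\le1$,
$$\|z(t)\|_{L^2(E)}^2=\varepsilon\int_0^t(2zz_{xx}-z_x^2)(t',0)\,dt'\lesssim\|h\|_1^2,$$
since multiplication by $1_{(0,t)}$ is uniformly bounded on $H^{1/3}$. By density, this proves the claims for $K=1$.

On $E$, the derivative $z_x$ is a potential of the same kind, with $\hat h$ replaced by a constant matrix times $k\hat h$. So the same bounds hold for $z_x$ on $E$, with $\|h\|_2$ in place of $\|h\|_1$. Now use (6) and (15). ∎

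Define $\Lambda:\mathbf B\to\mathbf A$ by
$$\Lambda b=(-\varepsilon b_1+2b_0,\ -\varepsilon b_2+2b_1,\ \varepsilon\partial_tb_0+2b_2),$$
and put $\mathcal Bh=B\Lambda b[z]$. Since $y'''=-y$, the $j$th block of the $l$th column of the symbol of $\mathcal B$ is
$$k^{j+1}\Big(-A_j\big(\varepsilon\,\partial_xy^l\big)^{(j)}(0)+O(|k|^{-1})\Big).$$
The map $y\mapsto\varepsilon y'$ is an automorphism of $\mathcal Y$. So, by (L), the leading $d\times d$ matrix is invertible. Fix $\gamma$ so large that the error term can be absorbed for all $\operatorname{Re}\lambda\ge\gamma$. Then $\mathcal B$ is invertible, and
$$\|\mathcal B^{-1}g\|_{1;K}\lesssim\|g\|_{\mathbf A;K}.\tag{18}$$
The number $\gamma$ and all constants are uniform when the matrices $A_{ji}$ range over a bounded set.

## 5. Construction for small data

On an edge with sign $\varepsilon$ we use the Miura map with $\iota=-\varepsilon$. Put
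$$D_K=\sum_e\|R_K\phi_e\|_2+\|g\|_{\mathbf A;K},$$
and assume that $D_1\le\eta$, with $\eta$ small.

### 5.1. The Gardner datum

Let $\bar r=M^{-1}\phi$, and let $r_0$ be the even extension of $\bar r|_E$. By the choice of $\iota$, the function $r_0$ depends only on $\phi|_E$.

On the opposite half-line $E'$ we have $M\bar r=0$. Hence $\|\bar r\|_{H^1(E')}\lesssim\|\bar r\|_2$. Let $c$ be the limit of $\bar r$ at $0$ from $E'$. Then $M(1_{E'}\bar r)=c\,\delta$, so
$$\phi=M(1_Er_0)+c\,\delta.\tag{19}$$
Both $r_0$ and $c$ depend continuously on $\phi$, and
$$\|r_0\|_{L^2;K}+K^{-1}|c|+\sum_\pm\|1_{\pm x>0}\chi(r_0-c)\|_{L^2;K}\lesssim D_K.\tag{20}$$
Indeed, $\|\bar r\|_{L^2;K}\lesssim D_K$ by Lemma 3, and even reflection is bounded on $L^2$ and on $H^1$. This bounds the first two terms. For the third, use evenness and note that $1_E\chi(r_0-c)$ differs from $\chi(\bar r-c)$ by $1_{E'}\chi(\bar r-c)$. That function has $H^1(\mathbb R)$ norm $O(\|\bar r\|_2)=O(KD_K)$.

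Let $q=S(r_0,0)$. Then $L(\chi q)=H_x+H_0$, where
$$H=\chi N(q)+3\chi'q_x,\qquad H_0=\chi'''q-\chi'N(q).$$
Extend $H$ and $H_0$ by zero for $t>1$, and let $b[q]$ be the traces given by Lemma 6 with datum $\chi r_0$. They depend continuously on $r_0$. For $t<1$ they are the traces of $q$, with flux $N(q)$.

Put $\mathbf c=(c1_{t>0},0,0)$. These are the traces of the stationary solution $c\chi$ of $Lv=c\chi'''$. Subtract this solution and apply Lemma 6, (20) and Proposition 5(i). This gives $\|b[q]-\mathbf c\|_{\mathbf B;K}\lesssim D_K$.

Now $\Lambda\mathbf c=(2c1_{t>0},0,\varepsilon c\,\delta(t))$ and $1_{t>0}\in\mathcal H^1$. Hence
$$\|b[q]-\mathbf c\|_{\mathbf B;K}+\big\|\Lambda b[q]-(0,0,\varepsilon c\,\delta(t))\big\|_{\mathbf A;K}\lesssim D_K.\tag{21}$$

### 5.2. The nonlinear vertex terms

Define
$$P(b)=\big(b_0^2,\ \ 2b_0b_1-\varepsilon N(b_0),\ \ 2b_0b_2-b_1^2+b_0^4+4b_0^3\big),$$
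and let $\zeta=\chi(t)$. For $j=0,1,2$ we have the Sobolev product rules
$$H^{1/3}\cdot H^{(1-j)/3}\subset H^{-j/3},\qquad H^{2/3}\cdot H^{(1-j)/3}\subset H^{(1-j)/3},\qquad L^2\cdot L^2\subset H^{-2/3}.\tag{22}$$
Apart from the term $-b_1^2$, the $j$th component of $P$ is $b_0m_j$, where
$$m_0=b_0,\qquad m_1=2b_1-\varepsilon(2b_0^2+6b_0),\qquad m_2=2b_2+b_0^3+4b_0^2.$$
Since $H^{1/3}\subset L^6$, we have $m_j\in H^{(1-j)/3}$ locally. So, by (22), the maps $b\mapsto P(\zeta b)$ from $\mathbf B$ to $\mathbf A$, and $a_0\mapsto Q(\zeta a_0)$ from $\mathcal H^0$ to $\mathcal H^{-2}$, have Lipschitz constant $O(\varrho)$ on balls of radius $\varrho\le1$. On such balls we also have
$$\|P(\zeta b)\|_{\mathbf A;K}\lesssim\varrho\big(\|b-\mathbf c\|_{\mathbf B;K}+K^{-1}|c|\big),\qquad\|Q(\zeta a_0)\|_{-2;K}\lesssim\varrho\|a_0\|_{0;K}.\tag{23}$$
To see this, freeze $m_j$ and split the factor $b_0$ into $c1_{t>0}$ and the two parts given by (15). The first part contributes $c\zeta m_j\in H^{(1-j)/3}$, and (22) handles the other two. In $b_1^2$ and in $Q$, freeze one factor and split the other, using $L^2\cdot L^2\subset H^{-2/3}$ and $H^{1/3}\cdot L^2\subset H^{-1/3}$.

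### 5.3. The contraction

The unknown is $\xi=(F,h)$. Each $F_e\in L^2((0,1)\times\mathbb R)$ is supported in $|x|\le2$, and $h\in(\mathcal H^1)^d$. Write $\|\xi\|_K=\|F\|_{L^2;K}+\|h\|_{1;K}$.

Given $\xi$, let $z$ be the potential of $h$, and define on each edge
$$f=F_x-\mathcal Ch,\qquad\rho=S(r_0,f),\qquad G=N(\rho)-N(q),\qquad F^*=N(\rho+\chi z)-N(\rho).$$
Let $v^\sharp$ solve $Lv^\sharp=(G+F^*)_x$ with $v^\sharp(0)=0$, where the force is extended by zero for $t>1$. Let $b^\sharp$ be its traces. Set
$$b=b[q]+b[z]+b^\sharp,\qquad a=\Lambda b-(0,0,\varepsilon c\,\delta(t))+P(\zeta b),\tag{24}$$
$$h^*=h+\mathcal B^{-1}\big(g-Ba-(0,0,Q(\zeta a_0))\big),\qquad\xi^*=(F^*,h^*).\tag{25}$$
In (25), the term $h$ cancels the contribution of $\Lambda b[z]$.

Let $\|\xi\|_1\le\varrho$, where $\eta\le\varrho\ll1$. By Lemma 7, $\|f\|_{\mathcal F;K}\lesssim\|\xi\|_K$. Proposition 5(i) and (iii), Hölder's inequality and Lemma 6 give
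$$\|\rho\|_{X;K}+\|z\|_{Y;K}\lesssim D_K+\|\xi\|_K,$$
$$\|F^*\|_{L^2;K}+\|e^xG\|_{L^2;K}+\|b^\sharp\|_{\mathbf B;K}\lesssim\varrho\,(D_K+\|\xi\|_K).$$
Combining these with (18), (21) and (23), we get
$$\|\xi^*\|_K\le CD_K+C\varrho\|\xi\|_K.\tag{26}$$

For two points $\xi,\tilde\xi$ of the ball, $q$ is the same. Proposition 5(ii) and Lemma 7 give
$$\|\rho-\tilde\rho\|_W+\|z-\tilde z\|_Y\lesssim\|\xi-\tilde\xi\|_1,\qquad \|e^x(G-\tilde G)\|_{L^2}\lesssim\varrho\|\xi-\tilde\xi\|_1.$$
So the differences of $F^*$, $b^\sharp$, $P(\zeta b)$ and $Q(\zeta a_0)$ are all $O(\varrho\|\xi-\tilde\xi\|_1)$. Thus $\|\xi^*-\tilde\xi^*\|_1\le C\varrho\|\xi-\tilde\xi\|_1$.

Take $\varrho=2C\eta$ with $\eta$ small. Then $\xi\mapsto\xi^*$ is a contraction of the ball, uniformly in the data. By Proposition 5 it depends continuously on $(\phi,g)\in\mathcal D^{-1}$. Its fixed point therefore does too.

At the fixed point put $r=\rho+\chi z$. Then $r\in C_tL^2\cap L^2H^1_{loc}$ and $a\in\mathbf A$ depend continuously on the data. Since $\|\xi\|_K$ is finite, (26) gives
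$$\|\xi\|_K+\|r\|_{Y;K}\lesssim D_K\qquad\text{for all }K\ge1.\tag{27}$$

### 5.4. Return to KdV

**Lemma 8.** The function $u=(Mr)|_E$ is a solution of (1)–(2) on $[0,1]$, with traces $a$.

*Proof.* At the fixed point, (25) gives (4) for $t<1$. We must verify (3).

Both $\rho-q$ and $v^\sharp+1_E(1-\chi)z$ solve $LV=(G+F)_x-\mathcal Ch$ with zero datum. By Lemma 4 they are equal. So on $E$,
$$r=q+z+v^\sharp,\qquad N(q)+G+F=N(r).$$
Approximate $r_0$, $h$ and $G+F$ by $C_c^\infty$ functions. This gives smooth solutions of $Lr^m=H^m_x$ on $[0,1]\times\overline E$. Locally on $\overline E$ we have $r^m\to r$ in $C_tL^2\cap L^2H^1$ and $H^m\to N(r)$ in $L^2$. The traces converge to $b$ in $\mathbf B$. In particular, $b_0=r(\cdot,0)$ for $t<1$.

We claim that (3) holds with the following entries.

| function | flux | datum | traces |
|---|---|---|---|
| $r$ | $N(r)$ | $1_Er_0$ | $(b_0,\ b_1,\ b_2)$ |
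| $r_x$ | $N'(r)r_x$ | $(1_Er_0)_x$ | $(b_1,\ b_2+N(b_0),\ -\partial_tb_0)$ |
| $r^2$ | $3r_x^2+3r^4+8r^3$ | $1_Er_0^2$ | $(b_0^2,\ 2b_0b_1,\ 2b_0b_2-b_1^2+b_0^4+4b_0^3)$ |

The first row follows by passing to the limit. For the second, differentiate the first in $x$ and use $\partial_x(\mathbb 1V)=\mathbb 1V_x+\varepsilon V(t,0)\delta(x)$ with $V=r$ and $V=N(r)$.

For the third row, a smooth solution of $LV=H_x$ satisfies
$$L(V^2)=(3V_x^2+2VH)_x-2V_xH,\qquad (V^2)_{xx}-(3V_x^2+2VH)=2V(V_{xx}-H)-V_x^2.$$
Apply this to $r^m$, extend by zero, and pass to the limit, using (22) for the traces. In the limit, the term $2V_xH$ becomes $2r_xN(r)=(r^4+4r^3)_x$. Moving it into the flux adds $b_0^4+4b_0^3$ to the last trace. This proves the third row.

Now add the rows with coefficients $2$, $-\varepsilon$ and $1$. The function is $u$, and the flux is
$$2N(r)-\varepsilon N'(r)r_x+3r_x^2+3r^4+8r^3=3(-\varepsilon r_x+2r+r^2)^2=3u^2.$$
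The datum is $M(1_Er_0)$ and the traces are $\Lambda b+P(b)$. By (19), replacing the datum by $\phi$ subtracts $\varepsilon c\,\delta(t)$ from the last trace. The result is (24). ∎

## 6. Proof of Theorem 1

**Scaling.** For $0<\ell\le1$, the change $u\mapsto\ell^2u(\ell^3t,\ell x)$ replaces the data by $\ell^2\phi(\ell x)$ and $\ell^{2+j}g_j(\ell^3t)$. Their $\mathcal D^{-1}$ norm is at most $\ell^{1/2}R$. The matrices $A_{ji}$ become $\ell^{j-i}A_{ji}$, while $A_j$ and $Q$ do not change. So Section 5 applies, with uniform constants, when $\ell$ is a small multiple of $R^{-2}$. This defines $\Phi$ with $T=\ell^3$. From now on we work in the rescaled variables.

### Part (a)

The case $s=-1$ follows from Section 5. Let $\sigma=s+1\in(0,1)$. By Plancherel,
$$\sum_{K=1,2,4,\dots}K^{2\sigma}D_K^2\lesssim\|(\phi,g)\|_{\mathcal D^s}^2.$$
Each $D_K$ is a seminorm, so the tails of this series are uniformly small along any sequence that converges in $\mathcal D^s$. By (27), the part of $r(t)$ at frequencies above $K$ has $L^2$ norm $O(D_K)$, uniformly in $t$. Hence $r\in C_tH^\sigma$, and convergence in $C_tL^2$ improves to convergence in $C_tH^\sigma$. Finally, $M:H^\sigma\to H^{\sigma-1}$ is continuous.

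### Part (b)

*Regularity.* For these data $D_K\lesssim1/K$. Letting $K\to\infty$ in (27) gives $F\in L^2H^1$, $h\in\mathcal H^2$ and $r\in L^\infty H^1$. Hence $f\in L^2$. Also $r_0\in H^1$, and $r_0$ has compact support by the choice of $\iota$. Proposition 5(iv) and Lemma 7 now show that $u$ is in the Kato class.

*Solutions in $L^\infty H^1$ are in the Kato class.* This is clear on negative edges. On a positive edge take $\psi=(1-\chi)e^{2x}/(1+\nu e^{2x})$, with $\chi$ chosen nonincreasing on $x>0$. Mollification justifies the identity
$$\frac d{dt}\int\psi u^2+3\int\psi'u_x^2=\int\psi'''u^2-4\int\psi'u^3.$$
Since $u$ is bounded, the right side is at most $C(1+\int\psi u^2)$. Apply Gronwall's inequality, use the compact support of $\phi$, and let $\nu\downarrow0$.

*Uniqueness in the Kato class.* Let $u,\tilde u$ be two solutions in this class on $[0,T']$ with the same data. Testing (3) against $x^2\chi(x/\nu)$ and letting $\nu\downarrow0$ shows that $a_0=u(\cdot,0)$. This function is in $L^4_t$ by the trace inequality. The same holds for $\tilde a_0$.

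Fix $T''<T'$, and a smooth function $\vartheta(t)$ that equals $1$ for $t\le T''$ and vanishes near $T'$ and beyond. Put
$$V=\vartheta\,\mathbb 1(u-\tilde u),\quad H=3(u+\tilde u)V,\quad H_0=\vartheta'\,\mathbb 1(u-\tilde u),\quad\beta=\vartheta\big(Q(a_0)-Q(\tilde a_0)\big).$$
Then $LV=H_x+H_0$ on each edge, with zero datum. The traces $\alpha=\vartheta(a-\tilde a)$ satisfy $B\alpha=-(0,0,\beta)$.

In the rest of this argument $\gamma$ is a free large parameter, and the constants do not depend on it. On the edges,
$$\hat V=\Gamma'*\hat H+\Gamma*\hat H_0+y(kx)$$
for some $y$, depending on $\lambda$, in the complexification of $\mathcal Y$. Let $\Sigma=\|e^x\hat H\|_2+\|e^x\hat H_0\|_2$. By (16) and (17),
$$\hat\alpha_j=k^jy^{(j)}(0)+O(|k|^{j-1}\Sigma).$$
The vertex conditions and (L) then give $|y|\lesssim|k|^{-1}\Sigma+|k|^{-2}|\hat\beta|$. Using (16) and interpolating between $L^2$ and $H^1$, we obtain
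$$\|e^x\hat V\|_{H^{3/4}(\mathcal G)}\lesssim|k|^{-1/4}\Sigma+|k|^{-5/4}|\hat\beta|.$$

Let $\mathcal E=\|e^{x-\gamma t}V\|_{L^2H^{3/4}(\mathcal G)}$, which is finite. Since $u,\tilde u\in L^\infty L^2$ and $H^{3/4}\subset L^\infty$,
$$\|\Sigma\|_{L^2_\tau}\lesssim\mathcal E+e^{-\gamma T''}.$$
Since $a_0,\tilde a_0\in L^4$ and $L^{4/3}\subset H^{-1/4}$,
$$\big\||k|^{-3/4}\hat\beta\big\|_{L^2_\tau}\lesssim\|e^{-\gamma t}\beta\|_{L^{4/3}}\lesssim\|e^{-\gamma t}\alpha_0\|_{L^2}\lesssim\mathcal E.$$
Therefore $\mathcal E\le C\gamma^{-1/12}\mathcal E+Ce^{-\gamma T''}$. Letting $\gamma\to\infty$ shows that $V=0$ for $t<T''$. As $T''$ was arbitrary, $u=\tilde u$.

### Part (c)

Only the case $s<-\frac12$ needs proof. Replacing $\phi$ by $\phi+c'\delta$ leaves $r_0$ unchanged and, by (19), replaces $c$ by $c+c'$. The map (25) depends on $c$ only through $A_2(\varepsilon c)$. So $u$ depends only on the class of $\phi$.

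For almost every $t$, $u(t)$ is square integrable near the vertex, so its extension by zero defines an element of $\mathbf H^s$. The space $\mathbf H^s$ is the dual of
$$\mathcal V=\{\theta\in H^{-s}(\mathcal G):\ \varepsilon\theta(0)\in\operatorname{Ran}A_2^{\mathsf T}\}.$$
The subspace $\{\theta(0)=0\}$ has dual $H^s(\mathcal G)$, where continuity is known from (a). It has a finite-dimensional complement in $\mathcal V$, spanned by smooth compactly supported functions that are constant near the vertex on each edge.

Let $\theta$ be such a function, with $\varepsilon\theta(0)=A_2^{\mathsf T}\omega$. By (3),
$$\frac d{dt}\sum_e\int(\mathbb 1u)\,\theta=\langle\phi,\theta\rangle\delta(t)+\sum_e\int\mathbb 1\big(u\theta'''-3u^2\theta'\big)+\omega\cdot A_2a_2.$$
By (4) with $g_2=0$, the term $A_2a_2$ lies in $L^1+H^{-1/3}$ and is supported in $t\ge0$. Its primitive is therefore continuous and vanishes at $t=0$. So $\langle u(t),\theta\rangle$ has a continuous version with initial value $\langle\phi,\theta\rangle$. This version depends continuously on the data, uniformly in $t$, because $u\in L^2_{loc}$ and $a\in\mathbf A$ do. ∎

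## 7. Proof of Theorem 2

**(a)** We again use the rescaled variables. Fix a small nonzero $\theta\in C_c^\infty(E)$ on one edge. Put
$$\phi_m=M(\theta\cos mx),\qquad\phi=\theta^2/2,$$
with zero data on the other edges. The $\phi_m$ are small in $H^{-1}$, have a common compact support, and converge weakly to $\phi$. Hence $\phi_m\to\phi$ in $H^s$ for all $s<-1$.

The functions $r_m$ constructed in Section 5 solve $Lr_m=\partial_xN(r_m)$ on $E$, with $r_m(0)=\theta\cos mx$. They are bounded in $L^\infty L^2\cap L^2H^1_{loc}$, and their time derivatives are bounded in $L^2H^{-2}_{loc}(E)$. By the Aubin–Lions lemma, a subsequence converges to some $r$ in $L^2_tL^2_{loc}$ and in $C_tH^{-1}_{loc}$. We have $r(0)=0$, and along this subsequence $\Phi(\phi_m)\to Mr$ in distributions.

Suppose that $Mr=\Phi(\phi)$ on $(0,T')\times E$. By Theorem 1(b), $Mr\in L^\infty L^2$. So $\iota r_x=Mr-2r-r^2$ is bounded in $L^1_{loc}$ for $t$ outside a null set. For such $t$, the functions $r(t)$ lie in a compact subset of $L^2_{loc}$. Hence $r(t)\to0$ in $L^2_{loc}$, and $Mr(t)\to0$ in distributions, as $t\downarrow0$ through these times. But $\Phi(\phi)(t)\to\theta^2/2\ne0$, a contradiction.

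**(b)** By (L), $A_2\ne0$. Choose a small $c$ with $A_2(\varepsilon c)\ne0$. Suppose that $\Phi(c\delta)$ vanishes on some interval $(0,T')$. Then (3) forces $a_0=a_1=0$ and $a_2=-\varepsilon c\,\delta(t)$ for $t<T'$, which contradicts (4).

Now take $\phi_m$ smooth, compactly supported in the open edges, and converging to $c\delta$ in $\widetilde H^s(\mathcal G)$. Then $\phi_m\to0$ in $H^s(\mathcal G)$, while $\Phi(\phi_m)\to\Phi(c\delta)\ne0$ by Theorem 1(a). ∎
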